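\documentclass{amsart}
\usepackage{fullpage,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}{Example}
\newcommand\R{{\mathbb R}}
\newcommand\Co{{\mathcal C}}
\newcommand\G{{\mathcal G}}
\newcommand\Or{{\mathcal O}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\tr{\operatorname{tr}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Lip{\operatorname{Lip}}

\begin{document}

\title{Polynomial mixing for analytic geodesic flows of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geodesic flow of every closed real-analytic rank one manifold of nonpositive curvature, in any dimension, mixes the Liouville measure at a polynomial rate. We bound the distortion along large spheres by the time needed to contract them, and then compare the flow with a random perturbation.
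\end{abstract}
\maketitle

\section{Introduction}

Geodesic flows in nonpositive curvature are a classical example of Hamiltonian dynamics in which hyperbolicity is present but not uniform. If the curvature is negative, the flow is Anosov and its correlations decay exponentially \cite{Do, Li}. If the curvature may vanish, an orbit can follow a flat direction for a long time, and the motion becomes intermittent. For rank one manifolds, the work of Pesin, Ballmann--Brin and Burns \cite{Pe, BB, Bu} shows that the flow is mixing on the set of regular vectors. That set has full Liouville measure when the metric is real-analytic. These arguments give no rate of mixing.

Beyond the Anosov case, the only rates we know of for the Liouville measure are due to Lima, Matheus and Melbourne. In \cite{LMM} they obtain polynomial decay of correlations, and limit theorems, for surfaces whose curvature vanishes on a single closed geodesic and which are surfaces of revolution near it. Surfaces with a flat cylinder are treated in \cite{LMM2}. The rotational symmetry provides the Clairaut integral, from which one computes the long excursions and builds a Young tower. To our knowledge no rate was available for a general analytic surface, nor for any non-Anosov example of dimension three or more. In higher dimension the singular vectors need not form a finite union of orbits, and they can carry a chaotic dynamics of their own.

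We settle the analytic case: the flow is polynomially mixing whenever it is ergodic, see Theorem \ref{thm:main} and Corollary \ref{cor:main}. No symmetry is assumed, and nothing is assumed about the singular set. The exponent we obtain is small, and for the surfaces of \cite{LMM} it is worse than the one found there.

The strategy comes from the study by Liverani and Martens \cite{LM} of area preserving maps of the torus with a neutral fixed point. They control the degenerating angle between the stable and unstable directions, and deduce bounds on the expansion and on the holonomies. They use these to show that a small noise, inserted at long intervals, hardly changes the correlations. The rate is then read off from the noisy system, as in \cite{LSV}.

In \cite{LM} the estimates rest on an explicit description of the motion near the fixed point. We have no such description, and two ingredients replace it. The first is a distortion bound, valid in any nonpositive curvature, which is \emph{linear} in the time needed to contract (Lemma \ref{lem:grad}). Because it is linear, the Hopf argument at scale $\ve$ fails only on a set of measure $o(\ve)$, as in the tail bound of Sinai and Chernov \cite{SC}. The second ingredient replaces the Doeblin condition of \cite{LM} by a weak Poincar\'e inequality, in the sense of \cite{RW}, combined with an energy argument. As in \cite{KB}, the contact structure takes care of the flow direction.

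Section \ref{sec:results} states the results. Section \ref{sec:expansion} bounds the angle and the expansion, and section \ref{sec:distortion} bounds the distortion. Section \ref{sec:holo} studies a finite time version of the holonomies, which gives the Poincar\'e inequality of section \ref{sec:poincare}. The noise is introduced in section \ref{sec:random}, and the proof is completed in section \ref{sec:decay}. Section \ref{sec:lower} shows that in general nothing better than a power law is possible.

\section{The model and the results}\label{sec:results}

Let $M$ be a closed connected $\Co^\infty$ Riemannian manifold of dimension $d\geq2$ with nonpositive sectional curvature, and let $\widetilde M$ be its universal cover. The unit tangent bundle $SM$ has dimension $D:=2d-1$ and carries the Sasaki metric. We write $\vf_t$ for the geodesic flow, $X$ for its generator, $\theta$ for the contact form and $m$ for the normalized Liouville measure.

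For $x\in SM$ let $\gamma_x$ be the geodesic with initial vector $x$. In a parallel orthonormal frame of $(\gamma_x')^\perp$, the Jacobi equation reads
\[
\xi''=K_x(t)\,\xi ,
\]
where $K_x(t)$ is a symmetric matrix and $K_x(t)\geq0$. The vector $x$ is \emph{regular} if this equation has no constant solution other than zero. The manifold has \emph{rank one} if it has a regular vector.

\begin{thm}\label{thm:main}
Suppose that $M$ is real-analytic and has rank one. For each $\mu\in(0,1]$ there are $\kappa,C>0$ such that, for all $f,g\in\Co^\mu(SM)$ and $t\geq1$,
\begin{equation}\label{eq:main}
\left|\int f\cdot g\circ\vf_t\,dm-\int f\,dm\int g\,dm\right|\leq C\|f\|_{\Co^\mu}\|g\|_{\Co^\mu}\,t^{-\kappa}.
\end{equation}
\end{thm}

If $M$ does not have rank one, the flow is not ergodic \cite{BBE}. A nonpositively curved surface of negative Euler characteristic has rank one, and its flow is Anosov unless the curvature vanishes along some geodesic \cite{Eb}. Together with Lemma \ref{lem:lower}, these facts give the following.

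\begin{cor}\label{cor:main}
The geodesic flow of a closed real-analytic manifold of nonpositive curvature is either not ergodic or polynomially mixing. On such a surface of negative Euler characteristic it is always polynomially mixing, and unless it is Anosov the rate is not faster than polynomial.
\end{cor}

Analyticity is used only through two properties. Set
\[
\bar K^+(x):=\int_0^1K_x(t)\,dt,\qquad \bar K^-(x):=\int_{-1}^0K_x(t)\,dt .
\]
Let $\lambda(x)$ be $c_0$ times the smallest of the eigenvalues of these two matrices.\footnote{A function playing a similar role is used in \cite{BCFT}.} The small constant $c_0>0$ is fixed in Lemma \ref{lem:angle}. The function $\lambda$ is Lipschitz, $0\leq\lambda\leq1$, and $\lambda(-x)=\lambda(x)$. We ask that, for some $a\in(0,\frac12]$,
\begin{enumerate}
\item[(A1)] $\int\lambda^{-a}dm<\infty$;
\item[(A2)] for every small $\delta>0$, the set $\{\lambda\geq\delta\}$ contains a connected set of measure at least $1-\delta^a$.
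\end{enumerate}

\begin{thm}\label{thm:smooth}
If {\rm(A1)} and {\rm(A2)} hold, then so does \eqref{eq:main}, with $\kappa$ depending only on $d$, $a$ and $\mu$.
\end{thm}

\begin{exmp}
Consider a smooth surface whose curvature is negative outside finitely many disjoint simple closed geodesics, and is in modulus at least $c\,\dist^n$, where $\dist$ is the distance from them. Then $\lambda\geq c'\dist(\cdot,Z)^n$, where $Z\subset SM$ is a finite union of closed orbits. Since $Z$ has codimension two, {\rm(A1)} and {\rm(A2)} hold.
\end{exmp}

Theorem \ref{thm:main} follows from Theorem \ref{thm:smooth} and the next lemma.

\begin{lem}
If $M$ is real-analytic and has rank one, then {\rm(A1)} and {\rm(A2)} hold.
\end{lem}
\begin{proof}
The function $\rho:=\det\bar K^+\det\bar K^-\geq0$ is real-analytic on $SM$, and $\lambda\geq c\rho$. Since $K_x\geq0$, we have $\bar K^+(x)e=0$ if and only if $K_x(t)e=0$ on $[0,1]$. By analyticity in $t$, this holds if and only if $K_x(t)e=0$ on $\R$. The same is true for $\bar K^-$. Hence $\{\rho>0\}$ is the set of regular vectors, and it is open, invariant and nonempty.

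By the Weierstrass preparation theorem, $\rho$ is locally a nonvanishing function times a monic polynomial in one of the coordinates. Hence $\int\rho^{-b}dm<\infty$ for some $b>0$. This gives (A1), and also $m(\rho<\delta)\leq C\delta^b$.

The geodesic flow of a closed rank one manifold of nonpositive curvature is topologically transitive \cite{Ba}. Each component of $\{\rho>0\}$ is open and invariant, so there is only one. A real-analytic function on a closed manifold has finitely many critical values \cite{SS}. So, for small $\delta$, the flow of $\nabla\rho/|\nabla\rho|^2$ retracts $\{\rho>0\}$ onto $\{\rho\geq\delta\}$, and the latter set is connected. Thus (A2) holds with $a=\min\{b/2,1/2\}$.
\end{proof}

\begin{rem}
From now on {\rm(A1)} and {\rm(A2)} are assumed. The letters $C$ and $c$ stand for large and small positive constants that depend only on $M$ and $a$, and that may change from line to line. Matrix norms are Hilbert--Schmidt norms, and $\|\cdot\|_p$ and $\langle\cdot,\cdot\rangle$, when applied to functions, refer to $m$.
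\end{rem}

\section{An a priori expansion bound}\label{sec:expansion}

\subsection{A variational argument}
For $\ell>0$ define a symmetric operator $U_\ell(x)$ on $x^\perp$ by
\begin{equation}\label{eq:var}
\langle U_\ell(x)e,e\rangle:=\min\left\{\int_0^\ell\big(|\xi'|^2+\langle K_x\xi,\xi\rangle\big)\,dt\;:\;\xi(0)=e,\ \xi(\ell)=0\right\}.
\end{equation}
The minimizer is a Jacobi field, and it satisfies $\xi'(t)=-U_{\ell-t}(\vf_tx)\xi(t)$. In particular $|\xi|$ is decreasing. In $\widetilde M$, the operator $U_\ell(x)$ is the second fundamental form of the sphere of radius $\ell$ about $\gamma_x(\ell)$.

The unit normal fields of large spheres will play the role of the invariant manifolds. At $x$, the inward normal field of the sphere about $\gamma_x(\ell)$ is tangent to $\{(e,-U_\ell(x)e)\}$. The outward normal field of the sphere about $\gamma_x(-\ell)$ is tangent to $\{(e,U_\ell(-x)e)\}$. The form $\theta$ vanishes on both. By the next lemma, for $\ell\geq1$ the angle between these two spaces is at least $c\lambda(x)$.

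\begin{lem}\label{lem:angle}
If $c_0$ is small enough, then
\begin{equation}\label{eq:angle}
\max\{\ell^{-1},\lambda(x)\}\leq U_\ell(x)\leq\ell^{-1}+C .
\end{equation}
Moreover, for $\ell,\ell'\geq t\geq1$ and for nearby $x,y$, in a smooth local frame,
\begin{equation}\label{eq:modulus}
\|U_\ell(x)-U_{\ell'}(y)\|\leq Ct^{-1}+e^{Ct}\dist(x,y).
\end{equation}
\end{lem}
\begin{proof}
Dropping $K_x$ from \eqref{eq:var} gives $U_\ell\geq\ell^{-1}$. This also gives $U_\ell\geq\lambda$ when $\ell\leq1$. If $\ell\geq1$, then $|\xi(s)-e|\leq\|\xi'\|_{L^2(0,1)}$ on $[0,1]$, so
\[
\langle\bar K^+e,e\rangle\leq2\int_0^1\langle K_x\xi,\xi\rangle+C\int_0^1|\xi'|^2\leq C\langle U_\ell e,e\rangle .
\]
This fixes $c_0$. The upper bound follows by testing \eqref{eq:var} with a field that decreases linearly to zero on $[0,\min\{\ell,1\}]$.

Clearly $U_\ell\leq U_t$. Let $\xi$ be the minimizer for $\ell$, and let $\chi(s)=1-s/t$. An integration by parts shows that the energy of $\chi\xi$ on $[0,t]$ equals $\langle U_\ell e,e\rangle+\int_0^t\chi'^2|\xi|^2$. Hence $U_t\leq U_\ell+t^{-1}$. Finally, on $[0,t]$ the matrix $K_x$ is $e^{Ct}$-Lipschitz in $x$, and the minimizers satisfy $|\xi|\leq|e|$. So $U_t$ is $e^{Ct}$-Lipschitz in $x$, and \eqref{eq:modulus} follows.
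\end{proof}

\subsection{The time needed to contract}
Define
\[
\Lambda(x,t):=\int_0^t\lambda(\vf_sx)\,ds,\qquad P(x):=\int_0^\infty e^{-\Lambda(x,t)}dt\in[1,\infty].
\]
If $\ell\geq1$ and $\xi$ is a perpendicular Jacobi field along $\gamma_x$ with $\xi(\ell)=0$, then \eqref{eq:angle} implies
\begin{equation}\label{eq:contr}
|\xi(t)|+|\xi'(t)|\leq Ce^{-\Lambda(x,t)}|\xi(0)|,\qquad 0\leq t\leq\ell .
\end{equation}
For the bound on $\xi'$ when $t\geq\ell-1$, use that $|\xi(t)|\leq(\ell-t)|\xi(\ell-1)|$.

\begin{lem}\label{lem:tails}
For all $\delta,s,T>0$,
\[
m(\lambda\geq\delta,\ P>s)\leq C\delta^{-1}s^{-1-a},\qquad m\big(\Lambda(\cdot,T)<\sqrt T\big)\leq CT^{-a/2}.
\]
\end{lem}
\begin{proof}
For almost every $x$ we have $\lambda(\vf_tx)>0$ for almost every $t$. The measure $\lambda(\vf_tx)e^{-\Lambda(x,t)}dt$ has mass at most one, and $P(x)$ is the integral of $1/\lambda(\vf_tx)$ against it. By H\"older's inequality,
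\[
P(x)^{1+a}\leq\int_0^\infty\lambda(\vf_tx)^{-a}e^{-\Lambda(x,t)}dt .
\]
Multiply by $\lambda(x)$, integrate, and substitute $y=\vf_tx$. This gives
\[
\int\lambda P^{1+a}dm\leq\int\lambda(y)^{-a}\int_0^\infty\lambda(\vf_{-t}y)\,e^{-\int_0^t\lambda(\vf_{-s}y)ds}\,dt\,dm(y)\leq\int\lambda^{-a}dm ,
\]
and the first bound follows. The second follows from Jensen's inequality, which gives $\int(\Lambda(\cdot,T)/T)^{-a}dm\leq\int\lambda^{-a}dm$.
\end{proof}

It is essential below that the first bound decays faster than $s^{-1}$.

\section{Distortion}\label{sec:distortion}

Let $\gamma:[0,\ell]\to\widetilde M$ be a unit speed geodesic from $q$ to $p$, with initial vector $x$, and write $K=K_x$. Let $Y_\pm$ be the matrix solutions of $Y''=KY$ with
\[
Y_-(0)=0,\quad Y_-'(0)=I,\qquad Y_+(\ell)=0,\quad Y_+'(\ell)=-I .
\]
Set $J(q,p):=\det Y_-(\ell)$. This is the Jacobian of the exponential map in polar coordinates. For $0<t<\ell$ put
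\[
U^-:=Y_-'Y_-^{-1}=U_t(-\vf_tx),\qquad U^+:=-Y_+'Y_+^{-1}=U_{\ell-t}(\vf_tx).
\]
The Wronskian $Y_+^{T}(U^-+U^+)Y_-$ is constant, and equal to $Y_-(\ell)$ and to $Y_+(0)^T$. Hence $J$ is symmetric, and
\begin{equation}\label{eq:split}
J(q,p)=J(q,\gamma(t))\,J(\gamma(t),p)\,\det\big(U^-(t)+U^+(t)\big).
\end{equation}

\begin{lem}\label{lem:grad}
If $\ell\geq1$, then
\[
|\nabla_q\ln J(q,p)|\leq C\int_0^\ell e^{-\Lambda(x,t)}dt .
\]
\end{lem}
\begin{proof}
The derivative in the direction $x$ is $-\tr U_\ell(x)$, which is bounded. So let $q$ move with unit speed on the sphere of radius $\ell$ about $p$. A dot denotes the derivative with respect to this motion. The variation field $\xi$ is a perpendicular Jacobi field with $|\xi(0)|=1$ and $\xi(\ell)=0$.

\emph{The Green function.} Set
\[
G:=(U^-+U^+)^{-1},\qquad \Delta:=U^--U^+,\qquad h^2:=4\|K^{1/2}G\|^2+\|\Delta G\|^2 .
\]
By \eqref{eq:angle} we have $0<G(t)\leq\min\{t,\ell-t\}$. Also $\Delta G\to I$ as $t\to0$, and $\Delta G\to-I$ as $t\to\ell$. The Riccati equations $(U^-)'=K-(U^-)^2$ and $(U^+)'=(U^+)^2-K$ give
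\[
G'=\tfrac12(\Delta G+G\Delta),\qquad \Delta'=2K-\tfrac12(G^{-2}+\Delta^2).
\]
Thus $(\tr G^2)'=2\tr(G^2\Delta)$, and a direct computation yields
\begin{align}
[\Delta,G]'&=2[K,G],\label{eq:comm}\\
(\tr G^2)''&=h^2+2\|G^{1/2}\Delta G^{1/2}\|^2-(d-1).\label{eq:convex}
\end{align}

Let $0<s\leq\ell$. Take $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,s]$ and to $0$ beyond $2s$, with $|\chi''|\leq Cs^{-2}$. Multiply \eqref{eq:convex} by $\chi$ and integrate by parts twice on $[0,\ell]$. There are no boundary terms, because $G$ vanishes at both ends and $G'$ is bounded. Since $G(t)\leq t$, we get
\[
\int_0^sh^2\leq2(d-1)s+\int_0^\ell\chi''\tr G^2\leq Cs .
\]
Hence $\int_0^sh\leq Cs$ for every $s$. The function $e^{-\Lambda(x,t)}$ is nonincreasing in $t$, so it is a superposition of indicators of intervals $[0,s]$. Therefore
\begin{equation}\label{eq:hbound}
\int_0^\ell e^{-\Lambda(x,t)}h(t)\,dt\leq C\int_0^\ell e^{-\Lambda(x,t)}dt .
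\end{equation}

\emph{The variation.} Choose parallel frames $(e_i)$ along the moving geodesics, depending smoothly on the parameter. Variation of constants gives $\dot Y_-(\ell)=\int_0^\ell Y_+^T\dot KY_-\,dt$. Since $Y_-(\ell)=Y_+^TG^{-1}Y_-$ for each $t$, it follows that
\[
(\ln J)^{\textstyle\cdot}=\int_0^\ell\tr(G\dot K)\,dt .
\]
The matrix $K(t)$ is the value, at the frame $(\gamma',e_1,\dots,e_{d-1})$, of a smooth function on the compact orthonormal frame bundle of $M$. The velocity of this frame has two parts. One is a rotation of the $e_i$ among themselves, given by a skew matrix $\Omega(t)$. The other consists of the motion of the base point and of $\gamma'$, and has norm at most $C(|\xi|+|\xi'|)$. Accordingly
\[
\dot K=[K,\Omega]+\dot K_0 .
\]

The frames are parallel in $t$, so $\Omega'$ is given by the curvature tensor evaluated on $\gamma'$ and $\xi$. Thus $\|\Omega'\|\leq C|\xi|$. By \eqref{eq:comm}, and since $[\Delta,G]$ vanishes at both ends,
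\[
\left|\int_0^\ell\tr(G[K,\Omega])\right|=\frac12\left|\int_0^\ell\tr(\Omega'[\Delta,G])\right|\leq C\int_0^\ell|\xi|\,h .
\]

For a unit vector $v\in\R^{d-1}$, the function $k=\langle Kv,v\rangle$ on the frame bundle is nonnegative, with $\Co^2$ norm bounded independently of $v$. Such a function satisfies $|dk|\leq C\sqrt k$.\footnote{For surfaces, this property of the curvature is used in \cite{GW}.} Let $v_i$ be an orthonormal basis of eigenvectors of $G$, with eigenvalues $g_i$. Then
\[
|\tr(G\dot K_0)|\leq\sum_ig_i|\langle\dot K_0v_i,v_i\rangle|\leq C(|\xi|+|\xi'|)\sum_i|K^{1/2}Gv_i|\leq C(|\xi|+|\xi'|)\,h .
\]
The lemma now follows from \eqref{eq:contr} and \eqref{eq:hbound}.
\end{proof}

\begin{cor}\label{cor:dist}
Let $x,\bar x$ be inward unit normals, at points $q,\bar q$, of the sphere of radius $\ell\geq1$ about $p$. Suppose that $q$ and $\bar q$ are joined on the sphere by a curve of length $r$, and that $rP(x)\leq c$. Then
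\[
\dist(\vf_tx,\vf_t\bar x)\leq Cre^{-\Lambda(x,t)}\quad(0\leq t\leq\ell),\qquad\left|\ln\frac{J(\bar q,p)}{J(q,p)}\right|\leq CrP(x).
\]
\end{cor}
\begin{proof}
Let $x_s$, $0\leq s\leq r$, be the normals along the curve. Suppose that $\Lambda(x_s,t)\geq\Lambda(x,t)-1$ for all $t\leq\ell$ and all $s\leq s_0$. For these $s$, \eqref{eq:contr} gives $\dist(\vf_tx_s,\vf_tx)\leq Cre^{-\Lambda(x,t)}$. As $\lambda$ is Lipschitz, we get $|\Lambda(x_s,t)-\Lambda(x,t)|\leq CrP(x)\leq\frac12$. By continuity we can therefore take $s_0=r$. This proves the first bound, and the second follows from Lemma \ref{lem:grad}.
\end{proof}

\section{Holonomy}\label{sec:holo}

Fix $H\geq2$. No constant will depend on it. To $(x,\alpha)\in S\widetilde M\times(-2H,\infty)$ we attach the two points
\[
p(x):=\gamma_x(-H),\qquad p'(x,\alpha):=\gamma_x(H+\alpha).
\]
This is a diffeomorphism onto the set of pairs of distinct points of $\widetilde M$. By polar coordinates about $p$, and by the invariance of $m$, we have up to a constant factor
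\begin{equation}\label{eq:density}
dp\,dp'=J(p,p')\,dm(x)\,d\alpha .
\end{equation}

Given $(x,\alpha)$ and $(y,\beta)$, we exchange their future endpoints. Let $(z,\hat\beta)$ correspond to the pair $\big(p(x),p'(y,\beta)\big)$, and let $(\hat z,\hat\alpha)$ correspond to $\big(p(y),p'(x,\alpha)\big)$. Thus $z$ has the past of $x$ and the future of $y$. The map
\[
\Psi(x,\alpha,y,\beta):=(z,\hat\beta,\hat z,\hat\alpha)
\]
is a smooth involution wherever it is defined, and it commutes with the deck group. We use it only when $x,y,z,\hat z$ are close to each other, so we may regard it as acting on nearby pairs in $SM$. Put
\[
\Theta(x,\alpha):=\det\big(U_H(-x)+U_{H+\alpha}(x)\big).
\]

\begin{lem}\label{lem:holo}
Let $\delta\leq1$, $\ve\leq c\delta^2$ and $r:=\ve/\delta$. Suppose that $\alpha,\beta\in[0,1]$, $\dist(x,y)\leq\ve$ and $\lambda(x),\lambda(y)\geq\delta$. Suppose also that $P(\pm x),P(\pm y)\leq P_*$, where $rP_*\leq c$. Set $\tau:=\hat\beta-\beta$. Then the following hold, as do the corresponding statements for $\hat z$.
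\begin{enumerate}[(i)]
\item We have $|\tau|\leq Cr$. A curve of length at most $Cr$, made of outward normals of a sphere about $p(x)$, joins $x$ to $z$. A curve of length at most $Cr$, made of inward normals of a sphere about $p'(y,\beta)$, joins $\vf_\tau z$ to $y$.
\item For $0\leq t\leq H$,
\[
\dist(\vf_{-t}x,\vf_{-t}z)\leq Cre^{-\Lambda(-x,t)},\qquad\dist(\vf_ty,\vf_{t+\tau}z)\leq Cre^{-\Lambda(y,t)}.
\]
\item If $x$ and $y$ are joined by a curve of length at most $\ve$ along which $|\int\theta|\leq\ve^2$, then $|\tau|\leq Cr^2$.
\item The Jacobian of $\Psi$ with respect to $dm\,d\alpha\,dm\,d\beta$ is
\[
e^{\Or(rP_*)}\,\frac{\Theta(x,\alpha)\,\Theta(y,\beta)}{\Theta(z,\hat\beta)\,\Theta(\hat z,\hat\alpha)} .
\]
In particular it is at least $c\delta^{2d}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $q$ be the foot point of $x$. Let $\Sigma$ be the sphere of radius $H$ about $p(x)$, let $n$ be its outward normal, and let $\psi$ be the distance from $p'(y,\beta)$. By \eqref{eq:angle}, the fields $n$ and $\nabla\psi$ are uniformly Lipschitz near $q$. We have $n(q)=x$ and $-\nabla\psi(q)=x+\Or(\ve)$. So, on the disc of radius $c\delta$ about $q$ in $\Sigma$, we have $\lambda(n)\geq\delta/2$ and $\langle-\nabla\psi,n\rangle\geq\frac12$.

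The function $\psi$ is convex, and on this disc the second fundamental form of $\Sigma$ is at least $\delta/2$. Hence $\psi''\geq\delta/4$ along unit speed geodesics of $\Sigma$ in the disc. The gradient of $\psi|_\Sigma$ at $q$ is $\Or(\ve)$. It follows that $\psi|_\Sigma$ has a local minimum within distance $Cr$ of $q$. At that point $n=-\nabla\psi$, so the normal there is $z$.

Thus $\dist(z,y)\leq Cr$. The number $\tau$ is the difference of the values of $\psi$ at the foot points of $z$ and $y$, so $|\tau|\leq Cr$. The vectors $\vf_\tau z$ and $y$ are inward normals of one sphere. Projecting radially onto this sphere the segment between their foot points, we obtain the second curve. This proves (i), and (ii) follows from Corollary \ref{cor:dist}.

For (iii), consider the loop formed by the two curves in (i), the orbit segment from $z$ to $\vf_\tau z$, and the given curve. The integral of $\theta$ over it is $\tau+\Or(\ve^2)$. The loop has length $\Or(r)$, so by Stokes' theorem the integral is $\Or(r^2)$.

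For (iv), note that $\Psi$ permutes the four endpoints, so it preserves the product of their volumes. By \eqref{eq:density}, its Jacobian is
\[
\frac{J\big(p(x),p'(x,\alpha)\big)\,J\big(p(y),p'(y,\beta)\big)}{J\big(p(x),p'(y,\beta)\big)\,J\big(p(y),p'(x,\alpha)\big)} .
\]
Split the four factors by \eqref{eq:split} at the foot points of $x,y,z,\hat z$. This produces the quotient of the $\Theta$'s, times four quotients of the form $J(q_1,p_0)/J(q_2,p_0)$, one for each endpoint $p_0$. In each of these, $q_1$ and $q_2$ differ by a curve as in (i) and by a radial displacement of size $\Or(r)$. Corollary \ref{cor:dist} shows that each quotient is $e^{\Or(rP_*)}$. The last claim follows from \eqref{eq:angle}.
\end{proof}

\section{A weak Poincar\'e inequality}\label{sec:poincare}

Let $\delta>0$ be small, and set
\begin{equation}\label{eq:eps}
\ve:=\delta^{(4D+4)/a}.
\end{equation}
Let $T\geq\ve^{-6/a}$. Call a real function $w$ on $SM$ \emph{admissible} if
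\[
|w|\leq1,\qquad\Lip w\leq e^{\sqrt T/2},\qquad|Xw|\leq\ve^{-1/2}.
\]
The last condition bounds the Lipschitz constant of $w$ along orbits. The next proposition is a quantitative form of the Hopf argument.

\begin{prop}\label{prop:poincare}
Let $w_-,w_+$ be admissible, and suppose that
\[
\|w_-\circ\vf_{-T}-w_+\circ\vf_T\|_1\leq\ve^{2D+3}.
\]
Then $\|w_+-\bar w\|_1\leq C\delta^a$ for some constant $\bar w\in[-1,1]$.
\end{prop}
\begin{proof}
Set $F:=w_+\circ\vf_T$, $E:=|F-w_-\circ\vf_{-T}|$ and $b:=\delta^{-3}\ve^{1+a}$. Let $\G$ be the set of $x$ such that
\[
\lambda(x)\geq\delta/2,\qquad P(\pm x)\leq c\delta/\ve,\qquad\Lambda(\pm x,T)\geq\sqrt T .
\]
Lemma \ref{lem:tails} gives $m(\{\lambda\geq\delta/2\}\setminus\G)\leq Cb$.

\emph{Step 1: pairs.} Say that a pair $(x,y)$ is \emph{almost horizontal} if it satisfies the hypothesis of Lemma \ref{lem:holo}(iii). Let $\omega$ be a measure on almost horizontal pairs in $\{\lambda\geq\delta/2\}^2$. Suppose that both its marginals are at most $m$, and that $\omega\leq C\ve^{-2D}m\times m$. We claim that
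\begin{equation}\label{eq:pairs}
\int|F(x)-F(y)|\,d\omega\leq Cb .
\end{equation}

The pairs outside $\G\times\G$ contribute at most $Cb$. To the others we apply Lemma \ref{lem:holo}, with $H=T$ and with $\delta/2$ in place of $\delta$. By (ii) and (iii), for all $\alpha,\beta\in[0,1]$,
\[
|F(x)-F(z)|\leq E(x)+E(z)+Ce^{-\sqrt T/2},\qquad|F(z)-F(y)|\leq Ce^{-\sqrt T/2}+C\ve^{3/2}\delta^{-2}.
\]
Integrate with respect to $d\omega\,d\alpha\,d\beta$. By (iv) and the injectivity of $\Psi$, the term $E(z)$ contributes at most $C\ve^{-2D}\delta^{-2d}\|E\|_1\leq Cb$. The other terms also contribute at most $Cb$, since $a\leq\frac12$. This proves \eqref{eq:pairs}.

\emph{Step 2: balls.} Cover $SM$ by finitely many Darboux charts. They take values in the Heisenberg group $\R^{D-1}\times\R$, with $\theta$ the standard left invariant contact form. In these charts $m$ is a multiple of Lebesgue measure, so right translations preserve it. Call $g=(v,0)$ horizontal. For such $g$, the form $\theta$ vanishes along the curve $s\mapsto x\cdot(sv,0)$.

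Let $\lambda(x_0)\geq\delta$. The ball $B^*$ of radius $c\delta$ about $x_0$ lies in one chart, and $\lambda\geq\delta/2$ on it. Let $B$ be the concentric ball of radius $\varrho:=c'\delta^2$. If $c'$ is small enough, all the points used in this step lie in $B^*$.

Let $g$ be horizontal with $|g|\leq c\ve$. Let $x$ be distributed according to $m$ on a set $V$, and let $y$ be uniformly distributed in the coordinate ball of radius $c\ve^2$ about $xg$. Step 1 applies to the law of $(x,y)$ and to the law of $(xg,y)$. Hence
\[
\int_V|F(xg)-F(x)|\,dm\leq Cb .
\]

Every $g$ with $|g|\leq C\varrho$ is the product of a horizontal element and of a commutator of two horizontal elements, all of size at most $C\sqrt\varrho$. It is therefore a product of at most $C/\ve$ horizontal elements of size at most $c\ve$, with all partial products of size at most $C\sqrt\varrho$. Applying the last inequality to successive translates of $B$, we get $\int_B|F(xg)-F(x)|\,dm\leq Cb/\ve$. Now average over $g$. Writing $F_B$ for the mean of $F$ on $B$, we obtain
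\begin{equation}\label{eq:ball}
\int_B|F-F_B|\,dm\leq Cb/\ve .
\end{equation}

\emph{Step 3: chains.} Let $\mathcal U$ be the connected set given by (A2). Choose a maximal $\varrho/2$-separated subset of $\mathcal U$, and consider the balls of radius $\varrho$ about its points. They cover $\mathcal U$, and there are at most $C\varrho^{-D}$ of them. Call two of them adjacent if their centers are at distance less than $\varrho$. Since $\mathcal U$ is connected, so is the resulting graph.

Adjacent balls overlap in a set of measure at least $c\varrho^D$. By \eqref{eq:ball}, their means differ by at most $C\varrho^{-D}b/\ve$. So, if $\bar w$ is any one of the means,
\[
\int_{\mathcal U}|F-\bar w|\,dm\leq C\varrho^{-2D}b/\ve\leq C\delta^{-4D-3}\ve^a=C\delta .
\]
The complement of $\mathcal U$ contributes at most $2\delta^a$. Finally, $\|w_+-\bar w\|_1=\|F-\bar w\|_1$.
\end{proof}

\section{Random perturbations}\label{sec:random}

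The noise chooses the point anew, at random, inside a small cell. By \eqref{eq:modulus}, we only have a logarithmic modulus of continuity for the stable and unstable directions.\footnote{H\"older continuity can fail even on smooth surfaces \cite{BBB}.} We therefore take the cells much smaller than any power of $T^{-1}$. For large $T$ set
\[
\eta:=e^{-T^{1/4}},\qquad\bar\delta:=T^{-1/16}.
\]

Fix a smooth triangulation of $SM$, with each simplex contained in a chart. In each simplex take those cubes of the coordinate grid of side $\sqrt\eta$ that are contained in the simplex and whose center $x_0$ satisfies $\lambda(x_0)\geq2\bar\delta$. In such a cube introduce linear coordinates $(\zeta^u,\zeta^s,\zeta^0)$, using orthonormal bases of the three spaces
\[
E^u:=\{(e,U_T(-x_0)e)\},\qquad E^s:=\{(e,-U_T(x_0)e)\},\qquad\R X(x_0).
\]
By \eqref{eq:angle}, these coordinates are $C/\bar\delta$-Lipschitz. The \emph{cells} are the open cubes of the grid of side $\eta$, in the coordinates $\zeta$, that are contained in the big cube.

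Each cell has diameter at most $C\eta$, and $\lambda\geq\bar\delta$ on it. By (A1), the union of all the cells has measure at least $1-CT^{-a/16}$. Let $Q$ be the orthogonal projection of $L^2(m)$ onto the span of the indicators of the cells. Thus $Q$ averages over each cell, and gives zero outside the cells.

The next lemma is the analogue of the approximation lemma of \cite{LM}. It says that the noise does not affect the correlation between a function of the past and a function of the future.

\begin{lem}\label{lem:appr}
Let $|f|\leq1$ and $\Lip f\leq1$, and let $w$ be admissible. Let $u=f\circ\vf_{-s}$ with $s\geq0$, and let $k=w\circ\vf_T$. Then
\[
|\langle u,Qk\rangle-\langle u,k\rangle|\leq CT^{-a/16}.
\]
\end{lem}
\begin{proof}
Let $\nu$ be the sum, over the cells $R$, of the measures $m(R)^{-1}dm(x)\,d\alpha\,dm(y)\,d\beta$ on $(R\times[0,1])^2$. The marginals of $\nu$ in $x$ and in $y$ both equal the restriction of $m$ to the cells, and
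\[
\langle u,Qk\rangle=\int u(x)k(y)\,d\nu .
\]
Let $\G'$ be the set of quadruples such that
\begin{itemize}
\item $P(\pm x),P(\pm y)\leq\eta^{-1/2}$ and $\Lambda(y,T)\geq\sqrt T$;
\item $\alpha,\beta\in[\sqrt\eta,1-\sqrt\eta]$;
\item in the coordinates $\zeta$, both $x$ and $y$ are at distance at least $T^{-1/16}\eta$ from the boundary of their cell.
\end{itemize}
By Lemma \ref{lem:tails}, $\nu(\G')\geq1-CT^{-a/16}$.

On $\G'$ we apply Lemma \ref{lem:holo}, with $C\eta$ in place of $\ve$, with $\bar\delta$ in place of $\delta$, and with $H=\max\{s,T\}$. Thus $r=C\eta/\bar\delta$. By (i) and (ii), and since $|Xw|\leq T$,
\begin{equation}\label{eq:close}
|u(x)-u(z)|+|k(y)-k(z)|\leq CTr+Ce^{-\sqrt T/2}.
\end{equation}

All the points involved are within $C\sqrt\eta$ of $x_0$. Use \eqref{eq:modulus} with $t=cT^{1/4}$. It shows that all the operators $U$ involved agree with $U_T(\pm x_0)$ up to $CT^{-1/4}$. This has two consequences.

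First, the curves in (i) are tangent to $E^u$ and to $E^s$, respectively, up to an angle $CT^{-1/4}$. They have length at most $Cr$. Hence
\[
\zeta(z)=\big(\zeta^u(y),\zeta^s(x),\zeta^0(x)\big)+\Or(T^{-1/4}r/\bar\delta),
\]
and the error is $\Or(T^{-1/8}\eta)$. So $z$ lies in the same cell as $x$ and $y$, and so does $\hat z$. Also $\hat\alpha,\hat\beta\in[0,1]$.

Second, by (iv) the Jacobian of $\Psi$ is $1+\Or(T^{-1/4}/\bar\delta)$.

Since $\Psi$ is injective, it follows that $\Psi_*(\nu|_{\G'})\leq(1+CT^{-1/8})\,\nu$. The measure on the left has mass at least $1-CT^{-a/16}$. It is therefore within $CT^{-a/16}$ of $\nu$ in total variation, and
\[
\int_{\G'}u(z)k(z)\,d\nu=\langle u,k\rangle+\Or(T^{-a/16}).
\]
Together with \eqref{eq:close}, this proves the lemma.
\end{proof}

The function $Qk$ is not admissible, so we correct it in three ways.

\emph{Cutting off.} Let $\chi$ be the minimum of $1$ and of $\eta^{-2}$ times the distance from the complement of the cells. If $|k|\leq1$, then $\Lip(\chi Qk)\leq C\eta^{-2}$ and $\|\chi Qk-Qk\|_2^2\leq C\eta/\bar\delta$.

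\emph{Smoothing along the flow.} Fix a smooth, even, positive definite probability density $\varsigma$ supported in $[-1,1]$. Put $N:=6D+15$ and
\[
Sw:=\int w\circ\vf_{\ve^{1/3}s}\,\varsigma(s)\,ds,\qquad A:=I-(I-S)^N .
\]
By the spectral theorem, $0\leq S\leq I$ on $L^2$, and hence $0\leq A\leq I$. The operator $A$ is a polynomial in $S$ without constant term. So $\Lip(Aw)\leq C\Lip w$, $\|Aw\|_\infty\leq C\|w\|_\infty$ and $|XAw|\leq C\ve^{-1/3}\|w\|_\infty$. If $\|f\|_{\Co^{2N}}\leq1$ and $u=f\circ\vf_{-s}$, then $X^{2N}u$ is bounded uniformly in $s$. Taylor's formula then gives
\begin{equation}\label{eq:A}
\|u-Au\|_\infty\leq C\ve^{2N/3}=C\ve^{4D+10}.
\end{equation}

\emph{Truncation.} Let $\Pi w:=\max\{-1,\min\{1,w\}\}$.

The noisy evolution of observables is
\[
\mathcal Nw:=\Pi A\big(\chi Q(w\circ\vf_T)\big).
\]
For small $\delta$, it maps admissible functions to admissible functions.

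\begin{lem}\label{lem:energy}
Let $T\geq\ve^{-16(4D+10)/a}$ and $\|f\|_{\Co^{2N}}\leq1$. Let $u=f\circ\vf_{-s}$ with $s\geq0$, and let $w$ be admissible. Then
\[
\|u-\mathcal Nw\|_2^2\leq\|u-w\circ\vf_T\|_2^2-\tfrac13\|\mathcal Nw-w\circ\vf_T\|_2^2+C\ve^{4D+10}.
\]
\end{lem}
\begin{proof}
Set $k_0:=w\circ\vf_T$, $k_1:=\chi Qk_0$, $k_2:=Ak_1$ and $k_3:=\Pi k_2$. All these functions are bounded by $C$. It suffices to show, for $i=0,1,2$, that
\[
\|u-k_{i+1}\|_2^2\leq\|u-k_i\|_2^2-\|k_{i+1}-k_i\|_2^2+C\ve^{4D+10}.
\]
For $i=0$, we use that $Q$ is an orthogonal projection, which gives
\[
\|u-Qk_0\|_2^2=\|u-k_0\|_2^2-\|k_0-Qk_0\|_2^2+2\langle u,k_0-Qk_0\rangle .
\]
Lemma \ref{lem:appr} bounds the last term, and the effect of $\chi$ is smaller still. For $i=1$, apply the inequality $\|Av\|_2^2+\|v-Av\|_2^2\leq\|v\|_2^2$ to $v=k_1-u$, and use \eqref{eq:A}. For $i=2$, note that $\Pi$ is the nearest point projection onto a convex set that contains $u$.
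\end{proof}

\section{Decay of correlations}\label{sec:decay}

We now prove Theorem \ref{thm:smooth}. Suppose first that $\|f\|_{\Co^{2N}}\leq1$, $\int f\,dm=0$ and $\|g\|_{\Co^1}\leq1$. Given a large time $t$, define $\ve$ by
\[
t=\ve^{-n_*},\qquad n_*:=4D+9+16(4D+10)/a ,
\]
and define $\delta$ by \eqref{eq:eps}. Let $n:=\lceil\ve^{-4D-8}\rceil$ and $T:=t/n$. Then $T$ satisfies the hypotheses of Proposition \ref{prop:poincare} and of Lemma \ref{lem:energy}.

We let $f$ evolve forward without noise, and $g$ backward with noise:
\[
u_j:=f\circ\vf_{-jT},\qquad w_n:=\delta^{a/2}g,\qquad w_j:=\mathcal Nw_{j+1}\quad(0\leq j<n).
\]
All the $w_j$ are admissible. Set $I_j:=\|u_j-w_j\|_2^2$, so that $0\leq I_j\leq4$. By the invariance of $m$, we have $\|u_j-w_{j+1}\circ\vf_T\|_2^2=I_{j+1}$. Lemma \ref{lem:energy} therefore gives
\begin{equation}\label{eq:descent}
I_j\leq I_{j+1}-\tfrac13\|w_j-w_{j+1}\circ\vf_T\|_2^2+C\ve^{4D+10}.
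\end{equation}

Summing over $j$, we find $\sum_j\|w_j-w_{j+1}\circ\vf_T\|_2^2\leq C$. Hence two consecutive terms of this sum, say those with indices $j-1$ and $j$, are both at most $C/n$. For this $j$,
\[
\|w_{j-1}\circ\vf_{-T}-w_{j+1}\circ\vf_T\|_1\leq Cn^{-1/2}\leq\ve^{2D+3}.
\]
By Proposition \ref{prop:poincare}, $w_{j+1}$ is within $C\delta^a$ of a constant in $L^1$. The function $u_{j+1}$ has mean zero and is bounded by one, so
\[
I_{j+1}\geq\|f\|_2^2-2\langle u_{j+1},w_{j+1}\rangle\geq\|f\|_2^2-C\delta^a .
\]
On the other hand, \eqref{eq:descent} implies
\[
I_{j+1}\leq I_n+C\ve^2\leq\|f\|_2^2-2\delta^{a/2}\langle u_n,g\rangle+C\delta^a .
\]
Comparing the two bounds gives $\langle u_n,g\rangle\leq C\delta^{a/2}$. The same holds for $-g$. We have proved that
\begin{equation}\label{eq:smooth}
\left|\int f\cdot g\circ\vf_t\,dm\right|\leq C\,t^{-\kappa_0}\|f\|_{\Co^{2N}}\|g\|_{\Co^1},\qquad\kappa_0:=\frac{a^2}{8(D+1)n_*},
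\end{equation}
whenever $\int f\,dm=0$.

Finally, let $f,g\in\Co^\mu$. Mollify both at a scale $s$, and subtract the mean from the first. This changes the correlation by at most $Cs^\mu\|f\|_{\Co^\mu}\|g\|_{\Co^\mu}$. For the mollified functions, \eqref{eq:smooth} gives the bound $Cs^{-2N-1}t^{-\kappa_0}\|f\|_\infty\|g\|_\infty$. The choice $s=t^{-\kappa_0/(2N+2)}$ yields \eqref{eq:main} with $\kappa=\mu\kappa_0/(2N+2)$. \qed

\section{Lower bound}\label{sec:lower}

The following argument adapts the one used for the lower bound in \cite{LM}.

\begin{lem}\label{lem:lower}
Suppose that $K_{x_0}\equiv0$ for some $x_0\in SM$. Let $r\geq1$ be an integer, and suppose that, for all $f,g\in\Co^r$ and $t\geq1$,
\[
\left|\int f\cdot g\circ\vf_t\,dm-\int f\,dm\int g\,dm\right|\leq\omega(t)\|f\|_{\Co^r}\|g\|_{\Co^r}.
\]
Then $\omega(t)\geq c_r\,t^{-3(D+r)}$ for all large $t$, with $c_r>0$.
\end{lem}
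\begin{proof}
Let $Z$ be the closure of the orbit of $x_0$. Since $\lambda=0$ on $Z$, we have $Z\neq SM$. Fix a smooth $g\geq0$, not identically zero, that vanishes near $Z$.

The Jacobi fields along $\gamma_{x_0}$ are affine. So $\|d\vf_s\|\leq Ct$ at the points of this orbit, for $0\leq s\leq t$. Let $e_j:=\dist(\vf_jx,\vf_jx_0)$. Variation of constants, in exponential charts along the orbit, gives
\[
e_j\leq Cte_0+Ct\sum_{i<j}e_i^2\qquad(j\leq t),
\]
as long as the $e_i$ remain small. If $e_0\leq ct^{-3}$, it follows by induction that $e_j\leq2Cte_0$ for all $j\leq t$.

Take a bump function $f\geq0$ supported in the ball of radius $ct^{-3}$ about $x_0$, with $\int f\,dm\geq ct^{-3D}$ and $\|f\|_{\Co^r}\leq C_rt^{3r}$. For large $t$ we have $f\cdot g\circ\vf_t=0$, and the claim follows.
\end{proof}

\begin{rem}
Several questions remain. The exponent $\kappa$ is too small to make the correlations integrable, so our result does not give a central limit theorem. It is natural to expect that the true rate is governed by the measure of the orbits that stay near the singular set up to time $t$. For smooth metrics that violate {\rm(A1)} or {\rm(A2)} we obtain no rate, although sections \ref{sec:distortion} and \ref{sec:holo} use neither property. Finally, one would like to treat incomplete metrics. An example is the Weil--Petersson metric on the non-exceptional moduli spaces, whose geodesic flow is known not to mix faster than polynomially \cite{BMMW}.
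\end{rem}

\end{document}
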